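\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\hlambda}{\widehat{\lambda}}
\newcommand{\ux}{\mathbf{x}}
\newcommand{\uy}{\mathbf{y}}
\newcommand{\uz}{\mathbf{z}}
\newcommand{\mm}{\mathrm{m}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\et}{\quad\mbox{and}\quad}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\begin{document}

\title[Successive powers and a Thue--Siegel principle]
{Approximation to successive powers of a real number and a Thue--Siegel principle in large degree}
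\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\kappa<1/4$. We prove that, for all large $n$, every transcendental real number $\xi$ satisfies $\hlambda_n(\xi)^{-1}\ge n/2+n^{3/4}(\log\log n)^\kappa$, where $\hlambda_n(\xi)$ is the uniform exponent of rational approximation to $1,\xi,\dots,\xi^n$. In the bound of Po\"els and Roy, the second term has order $\sqrt n$. For Mahler's $S$-numbers we obtain a second term of order $n$. The same gains follow for approximation by algebraic integers. The main tool is a Thue--Siegel principle whose auxiliary polynomial involves many conjugates of each approximation.
\end{abstract}

\maketitle

\section{Introduction}

In 1969, Davenport and Schmidt \cite{DS} reduced the approximation of a real number $\xi$ by algebraic integers to a question on the powers of $\xi$. Let $\hlambda_n(\xi)$ be the supremum of the numbers $\lambda$ for which the system
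\[
 |x_0|\le X,\qquad \max_{1\le k\le n}|x_0\xi^k-x_k|\le X^{-\lambda}
\]
has a non-zero solution in $\bZ^{n+1}$ for every large $X$. Let $\tau_{n+1}(\xi)$ be the supremum of the numbers $\tau$ for which $|\xi-\alpha|\le H(\alpha)^{-\tau}$ has infinitely many solutions in algebraic integers $\alpha$ of degree at most $n+1$, where $H$ is the naive height. For $[\bQ(\xi):\bQ]>n\ge2$, they proved that
\begin{equation}\label{eq:DS}
 \tau_{n+1}(\xi)\ge 1+\hlambda_n(\xi)^{-1}
 \et \hlambda_n(\xi)^{-1}\ge\lfloor n/2\rfloor .
\end{equation}
Laurent \cite{La}, Schleischitz \cite{Sc} and Badziahin \cite{Ba} improved the second bound by bounded amounts. Po\"els and Roy \cite[Theorem 1.1]{PR} then showed that
\begin{equation}\label{eq:PR}
 \hlambda_n(\xi)^{-1}\ge \frac n2+\frac{1-\log 2}{2}\sqrt n+\frac13 .
\end{equation}
To our knowledge, this is the best published estimate for large $n$. (See \cite{Po} for the dual problem.) Our main result is the following.

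\begin{theorem}\label{thm:main}
Let $0<\kappa<1/4$. There is an integer $n_0=n_0(\kappa)$ such that, for $n\ge n_0$ and $\xi\in\bR$ with $[\bQ(\xi):\bQ]>n$,
\[
 \hlambda_n(\xi)\le\frac1{n/2+n^{3/4}(\log\log n)^{\kappa}} .
\]
\end{theorem}

By \eqref{eq:DS}, it follows that $\tau_{n+1}(\xi)\ge n/2+n^{3/4}(\log\log n)^\kappa+1$.

One would like a second term proportional to $n$. We do not achieve this for all $\xi$, but we do under a Diophantine condition. Let $\omega_n(\xi)\ge n$ be Mahler's exponent, the supremum of the numbers $\omega$ such that $0<|P(\xi)|\le H(P)^{-\omega}$ for infinitely many $P\in\bZ[T]$ of degree at most $n$.

\begin{theorem}\label{thm:S}
There is an absolute constant $c_0>0$ such that, for $n\ge2$ and $\xi\in\bR$ with $[\bQ(\xi):\bQ]>n$,
\[
 \hlambda_n(\xi)^{-1}\ge\Big(\frac12+c_0\sqrt{n/\omega_n(\xi)}\Big)n .
\]
In particular, $\sup_{n}n\hlambda_n(\xi)<2$ when $\xi$ is an $S$-number, that is, a transcendental number with $\omega_n(\xi)=O(n)$.
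\end{theorem}

Both results start from the same observation. If $\hlambda_n(\xi)$ is close to $2/n$, then some algebraic number of degree at most $n$ has two very good algebraic approximations of much smaller degree. To prove Theorem \ref{thm:main}, we exclude this by the next result, in which $h$ is the absolute logarithmic Weil height.

\begin{theorem}\label{thm:TS}
Let $0<c<1$ and $0<\kappa<1/4$, and let $n$ be large enough in terms of $c$ and $\kappa$. Then there are no complex algebraic numbers $\alpha$ and $\beta_1\ne\beta_2$ such that
\begin{gather*}
 \deg\alpha\le n,\qquad n^{1/5}\big(h(\alpha)+2\big)\le h(\beta_1)\le h(\beta_2),\\
 \deg\beta_i\le \sqrt n\,(\log\log n)^{2\kappa},\qquad
 |\alpha-\beta_i|\le e^{-cn\deg(\beta_i)h(\beta_i)}\qquad(i=1,2).
\end{gather*}
\end{theorem}

This is a Thue--Siegel principle in the sense of Bombieri \cite{Bo}. The usual auxiliary polynomial in two variables handles approximations of degree up to a small multiple of $\sqrt n$. To pass this threshold we use $N$ conjugates of each $\beta_i$, with $N\to\infty$, and impose vanishing conditions on all $N^2$ pairs. There are then more equations than unknowns, but the quantum Lov\'asz local lemma of Ambainis, Kempe and Sattath \cite{AKS} still provides a solution. The averaging over conjugates goes back to Wirsing \cite{Wi}, and our zero estimate is inspired by the descent to products of subvarieties of Faltings and W\"ustholz \cite{FW}.

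Section \ref{sec:heights} collects standard estimates. In Section \ref{sec:minimal}, we use results of \cite{BS,PR} to produce a polynomial relation between two minimal points. In Section \ref{sec:main}, we prove Theorem \ref{thm:S} and reduce Theorem \ref{thm:main} to Theorem \ref{thm:TS}. The last three sections prove Theorem \ref{thm:TS}.

\section{Heights}\label{sec:heights}

We refer to \cite{BG} for the basic facts on heights. For a non-zero polynomial $\Psi$ with integer coefficients, let $\norm{\Psi}_1$ be the sum of the absolute values of its coefficients and let $\mm(\Psi)\ge0$ be the logarithm of its Mahler measure. The function $\mm$ is additive on products. Summing over the variables $z$ of $\Psi$, we have
\begin{gather}
 \mm(\Psi)\le\log\norm{\Psi}_1\le \mm(\Psi)+\textstyle\sum_z\deg_z\Psi,\label{eq:mahler}\\
 h(\Psi(p))\le\log\norm{\Psi}_1+\textstyle\sum_z h(p_z)\deg_z\Psi\label{eq:value}
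\end{gather}
for each algebraic point $p$. If $\gamma\ne0$ is algebraic, the mean of $\log^+(1/|\gamma'|)$ over the conjugates $\gamma'$ of $\gamma$ is at most $h(\gamma)$. This contains Liouville's inequality $\log|\gamma|\ge-\deg(\gamma)h(\gamma)$. Derivatives are always divided by the usual factorials, so that their values are Taylor coefficients.

For a subspace $V$ of $\bR^M$ defined over $\bQ$, let $H(V)$ be the covolume of $V\cap\bZ^M$ in $V$. Then $H(V)=H(V^\perp)\ge1$.

\begin{lemma}\label{lem:siegel}
Let $\alpha$ be algebraic of degree $D$. Let $S\subseteq\bQ^M$ be defined by $J$ linear equations over $\bQ(\alpha)$, each of logarithmic height at most $A$, and let $S_0$ be a subspace of $S$ of codimension $q\ge1$. Then $S\setminus S_0$ contains an integer point $\ux$ with $\log\norm{\ux}_\infty\le DJ(A+\log M)/q$.
\end{lemma}

\begin{proof}
The conjugates of the equations span $S^\perp$, so $\log H(S)\le DJ(A+\log M)$. By Bombieri and Vaaler \cite{BV}, $S$ has a basis of integer points whose maximum norms have product at most $H(S)$. At least $q$ of them lie outside $S_0$.
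\end{proof}

Until the end of Section \ref{sec:main}, we fix $n$ and $\xi\in\bR$ with $[\bQ(\xi):\bQ]>n$. The constants in $O(1)$ and $\ll$ may depend on $n$ and $\xi$, while those in $\lesssim$ and $\gtrsim$ are absolute. For non-zero $F\in\bZ[T]$ of degree at most $n$, put
\[
 v(F)=\mm(F)-\log|F(\xi)| .
\]
This is also additive on products. If $F$ and $G$ are coprime and non-constant, the usual estimate of their resultant (see \cite[\S4]{Po}) gives
\begin{equation}\label{eq:res}
 \min\{v(F),v(G)\}\le \mm(F)\deg G+\mm(G)\deg F+O(1).
\end{equation}
If $F$ is irreducible and $\beta$ is a root of $F$ closest to $\xi$, then $|\xi-\beta|\,|F'(\beta)|\ll|F(\xi)|$. Since $|\mathrm{Res}(F,F')|\ge1$, this yields
\begin{equation}\label{eq:root}
 -\log|\xi-\beta|\ge v(F)-2\,\mm(F)\deg F-O(1).
\end{equation}
We identify polynomials with their vectors of coefficients. If $F$ is primitive and if $p$ and $\deg F$ are bounded in terms of $n$, then \cite[Proposition 5.2]{RW} gives
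\begin{equation}\label{eq:RW}
 \log H\big(\langle F,TF,\dots,T^{p-1}F\rangle\big)=p\,\mm(F)+O(1).
\end{equation}
Finally, put $L(\ux)=\max_k|x_0\xi^k-x_k|$. As in \cite[Lemma 2.1]{PR}, integer points with at most $n+1$ coordinates satisfy
\begin{equation}\label{eq:wedge}
 \norm{\uy_1\wedge\dots\wedge\uy_d}\ll\sum_{i=1}^d\norm{\uy_i}\prod_{j\ne i}L(\uy_j).
\end{equation}

\section{A relation between two minimal points}\label{sec:minimal}

Let $\epsilon_0>0$ be a sufficiently small absolute constant. In this section and the next, we assume that $E$ is a positive integer with
\begin{equation}\label{eq:hyp}
 \hlambda_n(\xi)^{-1}<\tau:=n/2+E \et \epsilon:=E/n\le\epsilon_0 .
\end{equation}
In particular $n\ge1/\epsilon_0$. We put $\ell_0=\lfloor n/2\rfloor-E$, so that $\ell_0/\tau\ge1-5\epsilon$.

Let $(\ux_i)$ be the sequence of minimal points of $\xi$ in $\bZ^{n+1}$, as in \cite[\S5]{PR}. These points are pairwise linearly independent. The numbers $t_i=\log\norm{\ux_i}$ and $q_i=-\log L(\ux_i)$ increase to infinity, and $\liminf q_i/t_{i+1}=\hlambda_n(\xi)$.

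For $0\le k\le\ell\le n$, write $\ux^{(k,\ell)}=(x_k,\dots,x_{k+n-\ell})$. These \emph{blocks} satisfy $L(\ux^{(k,\ell)})\ll L(\ux)$. For given $\ell$, let $\UU^\ell(\ux)$ be their span, and let $\UU^\ell(\ux,\uy)=\UU^\ell(\ux)+\UU^\ell(\uy)$. For $A=\sum_{k\le\ell} A_kT^k$, put $A*_\ell\ux=\sum_kA_k\ux^{(k,\ell)}$. Then
\begin{equation}\label{eq:star}
 A*_\ell\ux=x_0A(\xi)(1,\xi,\dots,\xi^{n-\ell})+O\big(\norm{A}_1L(\ux)\big).
\end{equation}
We use two known facts.
\begin{itemize}
\item[(A)] (Badziahin and Schleischitz \cite[Lemma 3.1]{BS}, see \cite[Proposition 6.4]{PR}.) If $\ell\le n/2$ and $\hlambda_n(\xi)>1/(n-\ell+1)$, then $\dim\UU^\ell(\ux_i)=\ell+1$ for all large $i$.
\item[(B)] (Po\"els and Roy \cite[Proposition 3.1]{PR}.) The function $f(\ell)=\dim\UU^\ell(\ux,\uy)$, extended by $f(n+1)=0$, is concave. For some $m$, it is non-decreasing on $\{0,\dots,m\}$ and equal to $n-\ell+1$ for $\ell\ge m$.
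\end{itemize}
Fact (A) applies to every $\ell\le\ell_0$. Together with \eqref{eq:wedge}, it shows that, for large $i$,
\begin{equation}\label{eq:growth}
 \ell_0q_i-O(1)\le t_i<t_{i+1}\le\tau q_i,\quad\text{hence}\quad t_{i+1}\le(1+6\epsilon)t_i .
\end{equation}

\begin{lemma}\label{lem:small}
Each non-zero $F\in\bZ[T]$ of degree at most $\ell_0$ satisfies $v(F)\le n\,\mm(F)+O(1)$.
\end{lemma}

\begin{proof}
By (A), the integer point $F*_{\ell_0}\ux_i$ is non-zero for all $i$ beyond a bound independent of $F$. So \eqref{eq:star} gives $2\delta\le e^{t_i}|F(\xi)|+e^{\mm(F)-q_i}$ with $\delta=\delta(n,\xi)>0$. We may assume that $|F(\xi)|$ is small, and take $i$ maximal with $e^{t_i}|F(\xi)|\le\delta$. Then $q_i\le\mm(F)+O(1)$, and so
\[
 -\log|F(\xi)|\le t_{i+1}+O(1)\le\tau\,\mm(F)+O(1).\qedhere
\]
\end{proof}

\begin{definition}
An index $j$ is \emph{degenerate} if there is an irreducible $P\in\bZ[T]$ with $\ell_0<\deg P\le n$, $\mm(P)\le t_j/(30n)$ and $v(P)\ge t_j/2$.
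\end{definition}

\begin{prop}\label{prop:relation}
Let $j$ be large and non-degenerate. Suppose that $t_i=(1-\eta)t_j$ with $\epsilon\le\eta\le1/1400$. Then there is a non-zero $B\in\bZ[T]$ with
\[
 \deg B\le800E,\qquad \mm(B)\le19\eta t_j/n,\qquad v(B)\ge\eta t_j/2 .
\]
\end{prop}

\begin{proof}
Write $\ux=\ux_i$, $\uy=\ux_j$ and $t=t_j$. By \eqref{eq:growth}, we have $q_j\le3t/n$, $q_j-q_i\le7\eta q_j$ and $t-\ell_0q_i\le6\eta t$.

Let $f$ be as in (B), and let $k\ge1$ be minimal with $f(k)<2k+2$. As $2k=f(k-1)\le n-k+2$, we have $k\le\ell_0$. There are $A,B\in\bZ[T]$ of degree at most $k$, whose coefficients taken together have gcd $1$, such that
\begin{equation}\label{eq:relation}
 A*_k\ux+B*_k\uy=0 .
\end{equation}
By (A), $B\neq0$. Let $\ell$ be the largest integer in $[k-1,\ell_0]$ with $f(\ell)=\ell+k+1$, and put $d=f(\ell)$ and $U=\UU^\ell(\ux,\uy)$. From $k-1$ on, the increments of $f$ are at most $1$. So, if $\ell<\ell_0$, they are at most $0$ from $\ell$ on. In all cases, $d\ge f(\ell_0)\ge\ell_0+1$.

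We first show that $k\le800E$. If $\ell=\ell_0$, then $k\le n-2\ell_0\le 3E$. Suppose that $\ell<\ell_0$. The space $U$ has a basis made of $\ell+1$ blocks of $\uy$ and $k$ blocks of $\ux$. So \eqref{eq:wedge} gives
\begin{equation}\label{eq:HU}
 \log H(U)\le t-\ell q_j-kq_i+O(1)\le(\tau-d+1+7\eta k)q_j+O(1).
\end{equation}
Let $p=n-\ell+1-d=n-2d+k+2$ be the codimension of $U$. We claim that
\begin{equation}\label{eq:HUlow}
 \log H(U)\ge pq_j/100-O(1).
\end{equation}
This is clear if $p=0$. If $p\ge1$, then (B) shows that $f$ is constant on $\{\ell,\dots,n+1-d\}$. Thus $\UU^{n-d}(\ux,\uy)$ is a hyperplane of $\bR^{d+1}$, orthogonal to a primitive $Q\in\bZ[T]$ of degree at most $d$. Comparing dimensions, we get $U^\perp=\langle Q,\dots,T^{p-1}Q\rangle$. By \eqref{eq:RW}, it suffices to show that $\mm(Q)\ge q_j/100$.

Assume the contrary, so that $\mm(Q)\le t/(30n)$. Since $Q$ is orthogonal to $(y_0,\dots,y_d)$, we have $v(Q)\ge t-O(1)$. By Lemma \ref{lem:small}, the irreducible factors of $Q$ of degree at most $\ell_0$ contribute at most $t/30+O(1)$ to $v(Q)$. There is at most one other factor, counted with multiplicity, because $d\le\min\{2\ell+2,n-\ell\}\le(2n+2)/3$. This factor must exist, and it makes $j$ degenerate. The contradiction proves \eqref{eq:HUlow}.

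Comparing \eqref{eq:HU} and \eqref{eq:HUlow}, we find
\[
 k/200\le(1/100-7\eta)k\le\tau+2-d+(2d-2-n)/100 .
\]
The right side decreases with $d$ and is at most $4E$ for $d=\ell_0+1$. Hence $k\le800E$.

It follows that $\ell-k+1=d-2k\ge n/3$. The kernel $K$ of the map $(A',B')\mapsto A'*_\ell\ux+B'*_\ell\uy$ has dimension $\ell-k+1$, so it is spanned by the pairs $T^s(A,B)$ with $0\le s\le\ell-k$. Put $b=\log(\norm{A}_1+\norm{B}_1)$. Applying \eqref{eq:RW} to $A+T^{\ell+1}B$ gives $\log H(K)=(\ell-k+1)b+O(1)$. On the other hand, $K^\perp$ is the column space of the integer matrix of rank $d$ whose rows are the blocks of $\ux$ and $\uy$. Bounding its minors of order $d$ by \eqref{eq:wedge}, we get
\[
 \log H(K)\le t-(d-1)q_i+O(1)\le6\eta t+O(1).
\]
So $\mm(B)\le b\le19\eta t/n$. Finally, \eqref{eq:star} and \eqref{eq:relation} give $e^t|B(\xi)|\ll e^{b+t_i}$, whence $v(B)\ge\eta t/2$.
\end{proof}

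\section{Main proposition and proof of Theorems \ref{thm:main} and \ref{thm:S}}\label{sec:main}

We first apply the argument of Gelfond's criterion to the polynomials $B$.

\begin{lemma}\label{lem:F}
For each large non-degenerate $j$, there is an irreducible $F\in\bZ[T]$ of degree $d\ge1$ such that, with $a=\mm(F)/d$,
\[
 v(F)\gtrsim nda,\qquad nda/\epsilon\lesssim t_j\le C_1\epsilon n^2a,\qquad d\lesssim\epsilon^2n,
\]
where $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $t=t_j$, and let $\theta\in[\epsilon,10^{-4}]$. By \eqref{eq:growth}, some $i$ has $t_i=(1-\eta)t$ with $\theta\le\eta\le7\theta$. The polynomial $B$ of Proposition \ref{prop:relation} then satisfies
\begin{equation}\label{eq:Ftheta}
\begin{gathered}
 \deg B\le800E,\qquad \mm(B)\le800\,\theta t/n,\\
 3200\,v(B)\ge n\,\mm(B)+\theta t\deg(B)/E .
\end{gathered}
\end{equation}
By additivity, some non-constant irreducible factor $F_\theta$ of $B$ also satisfies \eqref{eq:Ftheta}. If $\theta\le\theta'\le2\theta$, then $F=F_\theta$ and $G=F_{\theta'}$ satisfy
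\[
 \mm(F)\deg G+\mm(G)\deg F\lesssim\epsilon\min\{v(F),v(G)\}.
\]
The minimum tends to infinity with $t$, so \eqref{eq:res} forces $F=\pm G$. Hence $F_\theta=\pm F$ does not depend on $\theta$. The choice $\theta=\epsilon$ gives $nda\lesssim\epsilon t$. The choice $\theta=10^{-4}$ and Lemma \ref{lem:small} give $td/E\lesssim nda$. These two bounds imply $d\lesssim\epsilon^2n$.
\end{proof}

\begin{prop}\label{prop:main}
Assume \eqref{eq:hyp}. There are irreducible $P,F_1,F_2\in\bZ[T]$ such that, writing $d_i=\deg F_i$ and $a_i=\mm(F_i)/d_i$, the number $a_1$ is arbitrarily large and
\begin{gather*}
 d_i\lesssim\epsilon^2n,\qquad v(F_i)\gtrsim nd_ia_i,\qquad a_2>2a_1,\qquad d_2a_2\gtrsim na_1,\\
 n/3\le\deg P\le n,\qquad \mm(P)\lesssim\epsilon na_1,\qquad v(P)\gtrsim nd_2a_2/\epsilon .
\end{gather*}
\end{prop}

\begin{proof}
If $j$ and $j+1$ are large and degenerate, \eqref{eq:res} shows that their polynomials $P$ agree up to sign. As $v(P)$ is finite, there are infinitely many non-degenerate indices.

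Let $F_1$ be given by Lemma \ref{lem:F} at a large non-degenerate index. Let $j$ be the first index with $t_j>2C_1\epsilon n^2a_1$, so that $t_j\lesssim\epsilon n^2a_1$. Let $j'\ge j$ be the first non-degenerate index from $j$ on, and let $F_2$ be given by Lemma \ref{lem:F} at $j'$. Then $a_2>2a_1$, and \eqref{eq:res} gives $\min\{v(F_1),v(F_2)\}\le2d_1d_2a_2$. Since $d_1\lesssim\epsilon^2n$, the minimum is $v(F_1)$. Thus $d_2a_2\gtrsim na_1$, and so
\[
 t_{j'}\gtrsim nd_2a_2/\epsilon\gtrsim n^2a_1/\epsilon .
\]
As $\epsilon$ is small, we deduce that $j'>j$. The indices $j,\dots,j'-1$ are therefore degenerate with the same $P$, which satisfies $\mm(P)\le t_j/(30n)$ and $v(P)\ge t_{j'-1}/2\ge t_{j'}/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:S}]
Put $x=\hlambda_n(\xi)^{-1}-n/2$ and $E=\lfloor x\rfloor+1$. By \eqref{eq:PR}, we have $1\le E\le4x$. If $E>\epsilon_0n$, the bound follows from $\omega_n(\xi)\ge n$. Otherwise, Proposition \ref{prop:main} yields infinitely many $P$ with $v(P)\gtrsim n\epsilon^{-2}\mm(P)$. Thus $\omega_n(\xi)\gtrsim n\epsilon^{-2}$, which means that $E\gtrsim n\sqrt{n/\omega_n(\xi)}$.
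\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:TS}]
If the bound fails for some large $n$, then \eqref{eq:hyp} holds with $E=\lceil n^{3/4}(\log\log n)^\kappa\rceil$. Take $P,F_1,F_2$ as in Proposition \ref{prop:main} with $a_1$ large, and let $\alpha,\beta_1,\beta_2$ be roots of them closest to $\xi$. Then
\[
 h(\beta_i)=a_i,\qquad h(\alpha)\lesssim\epsilon a_1,\qquad d_i\lesssim\sqrt n(\log\log n)^{2\kappa},
\]
and $d_1a_1\le d_2a_2$. By \eqref{eq:root}, we have $-\log|\xi-\beta_i|\gtrsim nd_ia_i$ and $-\log|\xi-\alpha|\gtrsim nd_2a_2$. This contradicts Theorem \ref{thm:TS}, applied with an absolute constant $c$ and any fixed exponent in $(\kappa,1/4)$.
\end{proof}

\section{A construction in two variables}\label{sec:two}

From now on, we fix $c$ and $\kappa$ and suppose that triples $(\alpha,\beta_1,\beta_2)$ as in Theorem \ref{thm:TS} exist for arbitrarily large $n$. Asymptotic notation now refers to $n\to\infty$, with constants depending only on $c$ and $\kappa$. We write
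\begin{gather*}
 D=\deg\alpha,\quad a_0=h(\alpha),\quad d_i=\deg\beta_i,\quad a_i=h(\beta_i),\quad g_i=d_ia_i,\\
 \Delta=[\bQ(\beta_1,\beta_2):\bQ],\qquad k=\lceil g_2/g_1\rceil,\qquad \Lambda=n^{1/5}.
\end{gather*}
Liouville's inequality for $\beta_1-\beta_2$ gives $cn\min\{g_1,g_2\}\le3\Delta a_2\le3d_1g_2$. Hence
\begin{equation}\label{eq:gap}
 g_2/g_1\ge cn/(3d_1)\ge n^{1/3} \et g_2\le kg_1\le2g_2 .
\end{equation}

Put $e=\lfloor cn/(100d_1)\rfloor$ and $r=\lceil nk/e\rceil$. By \eqref{eq:gap}, we have $1\le e\le k$ and $\max\{n,k\}\le r\ll kd_1$. Let $I\subseteq\bC[X,Y]$ be the intersection of the ideals $((X-\alpha')^k,Y-\alpha')$ over the conjugates $\alpha'$ of $\alpha$. We need a variant of Dyson's lemma, which we prove through numerical positivity in the spirit of Esnault and Viehweg \cite{EV}.

\begin{lemma}\label{lem:dyson}
For some positive multiple $\mu$ of $4$, there is $R_1\in I^\mu\cap\bQ[X,Y]$ of bidegree at most $(2\mu r,3\mu e)$ with $R_1(\beta_1,\beta_2)\ne0$.
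\end{lemma}

\begin{proof}
As $I$ has colength $Dk\le re$, it contains a non-zero $R_0$ of bidegree at most $(r,e)$. Let $\pi$ be the blow-up of $\bP^1\times\bP^1$ along $I$, with exceptional divisor $\cE$. We claim that $\mathcal L=\pi^*\cO(r,2e)-\cE$ is nef.

It is positive on contracted curves. Let $\Gamma\subset\bP^1\times\bP^1$ be an irreducible curve whose equation has bidegree $(p,q)$. The degree of $\mathcal L$ on its strict transform is $rq+2ep-J$, where
\[
 J=\sum\min\{k\ord(X-\alpha'),\ \ord(Y-\alpha')\},
\]
the sum running over the branches of $\Gamma$ through the points $(\alpha',\alpha')$. If $\Gamma$ is a vertical fibre then $J\le1$, and if it is a horizontal fibre then $J\le k\le r$. Suppose that $\Gamma$ is not a fibre. If $R_0$ does not vanish on $\Gamma$, then $J\le rq+ep$ by B\'ezout's theorem. Otherwise $q\le e$. The sum has at most $Dq$ terms, and $\Gamma$ has genus at most $(p-1)(q-1)$. So the Riemann--Hurwitz formula for the function $Y$, of degree $p$, gives $J\le Dq+2pq\le rq+2ep$. This proves the claim.

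For large $m$, the divisor $\pi^*\cO(m,m)-\cE$ is ample. Adding $(m-1)\mathcal L$ and a nef pull-back, we see that $\pi^*\cO(2r,3e)-\cE$ is ample. For large $\mu$, its $\mu$-th multiple has no base point, and $\pi_*\cO(-\mu\cE)=I^\mu$ (see \cite[Corollary 1.4.10 and Lemma 5.4.24]{Laz}). The lemma follows, since $I$ is defined over $\bQ$ and $(\beta_1,\beta_2)$ is not a zero of $I$.
\end{proof}

\begin{prop}\label{prop:Delta}
We have $d_1d_2\ge\Delta\gg n$. In particular, $d_i=n^{1/2+o(1)}$ for $i=1,2$.
\end{prop}

\begin{proof}
Put $\rho_1=\mu(2r+kd_1)$ and $\rho_2=\mu(3e+d_2)$. Then $\rho:=\rho_1+\rho_2\ll\mu kd_1$, so
\[
 \rho a_1\ll\mu g_2 \et n\rho(a_0+2)\ll n^{4/5}\mu g_2 .
\]
Let $S$ be the space of rational polynomials of bidegree at most $(\rho_1,\rho_2)$ whose Taylor coefficients of index $(i,j)$ at $(\alpha,\alpha)$ vanish for $i/k+j<\mu$. It is defined by at most $k\mu^2$ equations of height at most $\rho(a_0+1)$. Let $S_0$ be the subspace where the Taylor coefficients at $(\beta_1,\beta_2)$ with $i<k\mu/4$ and $j<\mu/4$ also vanish.

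The space $S$ contains the product of $R_1$ with any rational polynomial of bidegree at most $(\mu kd_1,\mu d_2)$, and $R_1$ is non-zero at the $\Delta$ conjugates of $(\beta_1,\beta_2)$. By Hermite interpolation, $S_0$ therefore has codimension $\Delta k\mu^2/16$ in $S$. Lemma \ref{lem:siegel} provides $R\in S\setminus S_0$ with integer coefficients and $\Delta\log\norm{R}_\infty\ll n^{4/5}\mu g_2$.

Let $\gamma\ne0$ be a Taylor coefficient of $R$ at $(\beta_1,\beta_2)$ with $i/k+j<\mu/2$. Expanding the corresponding derivative at $(\alpha,\alpha)$ and using $\log^+|\alpha|\le na_0$, we get
\[
 \log|\gamma|\le-\big(cn/2-O(n^{4/5})\big)\mu g_2 .
\]
On the other hand, \eqref{eq:value} and Liouville's inequality give
\begin{align*}
 -\log|\gamma|&\le\Delta\big(\log\norm{R}_\infty+O(\rho)+\rho_1a_1+\rho_2a_2\big)\\
 &\le\big(3ed_1+O(\Delta+n^{4/5})\big)\mu g_2 .
\end{align*}
Since $3ed_1\le3cn/100$, we conclude that $\Delta\gg n$.
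\end{proof}

\section{Generic lists of variables}\label{sec:generic}

We set
\[
 N=\lceil(\log\log n)^{2\kappa+1/2}\rceil .
\]
Since $4\kappa<2\kappa+1/2<1$, we have
\begin{equation}\label{eq:N}
 d_1d_2=o(nN) \et N\log N=o(\log\log n).
\end{equation}
The conjugates of $\beta_1$ and $\beta_2$ may satisfy relations of small degree and height. This section shows that many $N$-tuples of conjugates can nevertheless be parametrized by variables which satisfy no such relation.

Each variable $z$ is given a \emph{type} $i\in\{1,2\}$. We then put $a_z=a_i$ and $g_z=g_i$, and we let $\Omega_z=\Omega_i$ be the set of conjugates of $\beta_i$. For a list $\uz$ of variables, put $\Omega_\uz=\prod_z\Omega_z$. Densities in this finite set refer to the uniform probability measure. The \emph{weight} of a multi-index $(j_z)$ is $\sum_z g_zj_z$. For a holomorphic germ $\Psi$ at a point $p$, let $\ord_p\Psi$ be the least weight of a non-zero Taylor coefficient. The \emph{size} of a non-zero $\Psi\in\bZ[\uz]$ is
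\[
 s(\Psi)=\Lambda\,\mm(\Psi)+\textstyle\sum_z a_z\deg_z\Psi .
\]
Both $\ord_p$ and $s$ are additive on products. Define $s^*$ like $s$, with $\log\norm{\Psi}_1$ in place of $\mm(\Psi)$. As $a_z\ge\Lambda$, \eqref{eq:mahler} gives $s\le s^*\le2s$, and $s^*(\partial\Psi)\le4s(\Psi)$ for each non-zero first partial derivative $\partial\Psi$.

\begin{definition}
The list $\uz$ is \emph{$C$-generic} if, for each non-zero $\Psi\in\bZ[\uz]$, the points $p\in\Omega_\uz$ with $\ord_p\Psi>s(\Psi)/C$ have density at most $1/C$.
\end{definition}

The same property then holds for formal products of polynomials with positive real exponents, by additivity and rational approximation. The empty list is $C$-generic for every $C$.

A zero of a polynomial $f$ is called \emph{regular} if $\partial f/\partial z$ is non-zero there for \emph{every} variable $z$ that occurs in $f$.

\begin{lemma}\label{lem:extract}
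Let $2^{20N}\le C\le n^{1/20}$. Let $\uz$ be a $C^6$-generic list of at most $2N$ variables, and let $T$ be a new variable of type $i$ such that $(\uz,T)$ is not $C$-generic. Then there is a set $\cF$ of pairwise coprime irreducible polynomials of $\bZ[\uz,T]$ with the following properties.
\begin{itemize}
\item[(i)] Each $f\in\cF$ involves $T$ and some other variable, and involves only variables of type $i$.
\item[(ii)] $\sum_{f\in\cF}s(f)\le4C^2g_i$.
\item[(iii)] The points of $\Omega_\uz\times\Omega_i$ which are regular zeros of some $f\in\cF$ have density at least $1/(4C)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\Psi$, of size $s$, whose order exceeds $s/C$ on a subset of $\Omega_\uz\times\Omega_i$ of density greater than $1/C$. Factor it into irreducibles as $\Psi=\pm\prod f^{e_f}$. For $p\in\Omega_\uz$ and $b\in\Omega_i$, write
\[
 \ord_{(p,b)}f=c_f(p)+o_f(p,b),
\]
where $c_f(p)$ is the least order at $p$ of the coefficients of $f$ as a polynomial in $T$. Then $o_f\ge0$, and $o_f=0$ if $T$ does not occur in $f$. We bound three contributions to the order of $\Psi$.

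\emph{The coefficients.} The leading coefficient of $\Psi$ in $T$ has size at most $s$. So, outside a set of $p$ of density at most $C^{-6}$,
\begin{equation}\label{eq:content}
 \textstyle\sum_f e_fc_f(p)\le s/C^6 .
\end{equation}

\emph{The non-regular zeros.} Let $f$ be a factor with $m=\deg_Tf\ge1$. Write $f=\lambda\prod_\zeta(T-\zeta)$ over an algebraic closure of $\bC(\uz)$, and extend $\ord_p$ to a valuation $w$ of that field. Gauss's lemma gives $c_f(p)=w(\lambda)+\sum_\zeta\min\{0,w(\zeta)\}$, and so
\[
 o_f(p,b)=\sum_{w(\zeta-b)>0}\min\{g_i,w(\zeta-b)\}.
\]
Let $\partial f$ be the derivative of $f$ with respect to a variable that occurs in $f$. The resultant $\lambda^m\prod_\zeta\partial f(\zeta)$ is a non-zero element of $\bZ[\uz]$, of size at most $m(s^*(f)+s^*(\partial f))\le6s(f)^2/a_i$. We always have $w(\partial f(\zeta))\ge m\min\{0,w(\zeta)\}$. If $w(\zeta-b)>0$, which happens for at most one $b$, then Taylor expansion at $(p,b)$ gives
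\[
 w(\partial f(\zeta))\ge g_i^{-1}\min\{g_i,w(\zeta-b)\}\ord_{(p,b)}\partial f .
\]
Hence the order of the resultant at $p$ is at least $g_i^{-1}\sum_bo_f(p,b)\ord_{(p,b)}\partial f$.

At a non-regular zero of $f$, one of these derivatives has at least half the order of $f$. Indeed, let $g$ be the least weight of a variable of $f$. If $f$ has order at least $2g$, we differentiate with respect to that variable. Otherwise, any of the derivatives that vanishes will do, as it has order at least $g$.

Let $G_f$ be the product of the above resultants, so that $a_is(G_f)\le18Ns(f)^2$. Let $u_f(p)$ be the mean over $b\in\Omega_i$ of $o_f(p,b)$, with regular zeros counted as $0$. By the Cauchy--Schwarz inequality, $u_f(p)^2\le2a_i\ord_pG_f$. We now apply genericity to the formal product $\prod G_f^{e_f/s(f)}$. Outside a set of $p$ of density at most $C^{-6}$, we obtain
\begin{equation}\label{eq:sing}
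 \sum_fe_fu_f(p)\le s^{1/2}\Big(\sum_f\frac{e_fu_f(p)^2}{s(f)}\Big)^{1/2}
 \le\frac{6\sqrt N\,s}{C^3}.
\end{equation}

\emph{The mixed factors.} Suppose that $f$ involves variables of both types, and let $Y$ be one of type $2$. Counting along lines in the $Y$-direction, the regular zeros of $f$ have density at most $\deg_Y(f)/d_2\le s(f)/g_2$. At each of them, $f$ has order $g_1$. By \eqref{eq:gap}, the regular zeros of all such factors contribute at most $sn^{-1/3}$ to the mean order of $\Psi$.

\emph{Choice of $\cF$.} Let $\Sigma$ be the set of points $(p,b)$ where $\Psi$ has order greater than $s/C$ and where \eqref{eq:content} and \eqref{eq:sing} hold. Its density is at least $3/(4C)$. Let $\Sigma'\subseteq\Sigma$ have density at least $1/(2C)$. The integral of $\ord\Psi$ over $\Sigma'$ is at least $s/(2C^2)$, and the three contributions above total at most $s/(4C^2)$. The rest comes from regular zeros of factors which involve $T$ and only variables of type $i$. Such a factor has order $g_i$ at its regular zeros. Since $s=\sum e_fs(f)$, one of these factors $f$ has a set of regular zeros in $\Sigma'$ of density at least $s(f)/(4C^2g_i)$.

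Starting from $\Sigma'=\Sigma$, we put this $f$ in $\cF$, remove its regular zeros from $\Sigma'$, and repeat until $\Sigma'$ has density less than $1/(2C)$. This gives (ii) and (iii). If some $f\in\cF$ involved only $T$, it would be the minimal polynomial of $\beta_i$ up to sign. Then $s(f)\ge\Lambda g_i$, against (ii). So (i) holds.
\end{proof}

Let $\uz_i$ be a list of variables of type $i$, and let $\cF_i\subset\bZ[\uz_i,T]$ be a finite set of pairwise coprime irreducible polynomials satisfying (i). A \emph{frame of type $i$} consists of a point $p\in\Omega_{\uz_i}$ and a sequence $(f_1,b_1),\dots,(f_N,b_N)$ in $\cF_i\times\Omega_i$, such that the $b_l$ are distinct and each $(p,b_l)$ is a regular zero of $f_l$. We put $\Phi_i=\prod_{f\in\cF_i}f$ and $M_i=\deg_T\Phi_i$.

\begin{prop}\label{prop:frames}
There exist a number $C$ with $2^{20N}\le C\le n^{o(1)}$, a $C^{20N}$-generic list $\uz=(\uz_1,\uz_2)$ with at most $N$ variables of each type, and sets $\cF_1,\cF_2$ as above, such that for $i=1,2$
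\begin{equation}\label{eq:Phi}
 s(\Phi_i)\le\min\{C^3g_i,\ C^4M_ia_i\}
\end{equation}
and there are at least $C^{-5N}M_i^N|\Omega_{\uz_i}|$ frames of type $i$.
\end{prop}

\begin{proof}
Put $B_\nu=2^{(20N)^{2N+2-\nu}}$ for $0\le\nu\le2N+1$. By \eqref{eq:N}, $B_0=n^{o(1)}$. Take $\nu$ maximal such that some list $\uz$ of $\nu$ variables, at most $N$ of each type, is $B_\nu$-generic. Put $C=B_{\nu+1}$, so that $B_\nu=C^{20N}$.

If $\uz_i$ has $N$ variables, take $\cF_i=\{T-z\,;\,z\in\uz_i\}$. Then $M_i=N$ and $s(\Phi_i)=2Na_i$. At least half of the points $p$ have distinct coordinates, and each of these carries $N!$ frames. This suffices.

Otherwise, Lemma \ref{lem:extract} applies by maximality of $\nu$, and it provides $\cF_i$. Its conclusions give $d_i/(4C)\le M_i\le4C^2d_i$, and \eqref{eq:Phi} follows. By (iii), a proportion at least $1/(8C)$ of the points $p$ admit at least $d_i/(8C)\ge2N$ suitable values of $b$. Each of these points carries at least $(d_i/(16C))^N\ge(M_i/C^4)^N$ frames.
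\end{proof}

\section{A construction in many variables and proof of Theorem \ref{thm:TS}}

We keep the data of Proposition \ref{prop:frames} and set
\[
 u=\Big(\frac{8nN}{d_1d_2}\Big)^{1/2},\qquad r_1=\lceil ukd_1\rceil,\qquad r_2=\lceil ud_2\rceil .
\]
By \eqref{eq:gap}, \eqref{eq:N} and Proposition \ref{prop:Delta}, we have
\begin{equation}\label{eq:u}
 u\to\infty,\qquad u\le N,\qquad r_ia_i\le4ug_2,\qquad \frac{Dk}{r_1r_2}\le\frac1{8N}.
\end{equation}
Let $X_1,\dots,X_N$ be variables of type $1$, and $Y_1,\dots,Y_N$ variables of type $2$.

\begin{lemma}\label{lem:aux}
There is a non-zero $R\in\bZ[X_1,\dots,X_N,Y_1,\dots,Y_N]$, of degree less than $r_1$ in each $X_l$ and less than $r_2$ in each $Y_m$, which lies in the ideal $((X_l-\alpha)^k,Y_m-\alpha)$ for all $l,m$, and whose derivatives $R'$ of all orders satisfy
\begin{equation}\label{eq:HR}
 \log\big(3^{N(r_1+r_2)}\norm{R'}_1\big)\le Cg_2/\Lambda\le g_2 .
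\end{equation}
\end{lemma}

\begin{proof}
The rational polynomials with these degrees form a space of dimension $M=(r_1r_2)^N$. For a set $\Gamma$ of pairs $(l,m)$, let $S_\Gamma$ be the subspace defined by the corresponding conditions. Following \cite{AKS}, we show by induction on $|\Gamma|$ that, for each pair $\pi\notin\Gamma$,
\[
 \dim S_{\Gamma\cup\{\pi\}}\ge\big(1-1/(4N)\big)\dim S_\Gamma .
\]
Let $\Gamma'$ consist of the pairs of $\Gamma$ that share no variable with $\pi$. Since $|\Gamma\setminus\Gamma'|\le2N$, induction gives $\dim S_\Gamma\ge\frac12\dim S_{\Gamma'}$. The conditions for $\pi$ and for $\Gamma'$ bear on different tensor factors. So, by \eqref{eq:u}, the pair $\pi$ imposes at most $\dim S_{\Gamma'}/(8N)\le\dim S_\Gamma/(4N)$ independent conditions on $S_{\Gamma'}$, and hence on its subspace $S_\Gamma$. This completes the induction.

Thus the common solutions form a space of dimension at least $2^{-N}M$. It is defined by $J$ equations over $\bQ(\alpha)$ of height at most $(r_1+r_2)(a_0+1)$, with $DJ\le NM$. Lemma \ref{lem:siegel}, with $S_0=0$, gives an integer solution $R\ne0$ with
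\[
 \log\norm{R}_\infty\le2^NN^2(r_1+r_2)(a_0+2)\le2^{N+3}N^3g_2/\Lambda .
\]
Since $\norm{R'}_1\le4^{N(r_1+r_2)}\norm{R}_\infty$ and $C\ge2^{20N}$, \eqref{eq:HR} follows.
\end{proof}

A frame $\theta_i$ defines a holomorphic germ $\varphi_{\theta_i}=(\varphi_1,\dots,\varphi_N)$ at its point $p$, by the conditions $f_l(\uz_i,\varphi_l)=0$ and $\varphi_l(p)=b_l$. By (i) and regularity, no $\varphi_l$ is constant. For a pair $\theta=(\theta_1,\theta_2)$ of frames of types $1$ and $2$, we get a germ $\varphi_\theta=\varphi_{\theta_1}\times\varphi_{\theta_2}$ at a point $p_\theta\in\Omega_\uz$. Its value there is a point $b_\theta\in\Omega_1^N\times\Omega_2^N$. The group $\mathrm{Gal}(\overline\bQ/\bQ)$ acts on frames and on pairs, compatibly with the Taylor coefficients of these germs.

We order the derivatives of $R$ by weight, breaking ties in a fixed way. Let $R_\theta$ be the first one with $R_\theta\circ\varphi_\theta\ne0$, and let $\mu_\theta$ be its weight. We call $\theta$ \emph{good} if $\ord_{p_\theta}(R_\theta\circ\varphi_\theta)\le g_2/2$. This notion is Galois invariant. Since $\varphi_\theta$ respects types, composition with it does not lower orders. So good pairs satisfy
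\begin{equation}\label{eq:good}
 \ord_{b_\theta}R\le\mu_\theta+g_2/2 .
\end{equation}

\begin{lemma}\label{lem:zero}
The proportion of pairs that are not good is at most $1/C$.
\end{lemma}

\begin{proof}
Consider the $Q=M_1^NM_2^N$ tuples $\zeta$ made of $N$ roots of $\Phi_1$ followed by $N$ roots of $\Phi_2$, in an algebraic closure of $\bQ(\uz)$. Let $R_\zeta$ be the first derivative of $R$ with $R_\zeta(\zeta)\ne0$, and let $\lambda_i$ be the leading coefficient of $\Phi_i$ in $T$. By Galois invariance,
\[
 G=\lambda_1^{Nr_1Q/M_1}\lambda_2^{Nr_2Q/M_2}\prod_\zeta R_\zeta(\zeta)
\]
is a non-zero element of $\bQ(\uz)$. Each root of $\Phi_i$ occurs $NQ/M_i$ times in the tuples. Gauss's lemma, applied at each prime of $\bZ[\uz]$, thus shows that $G\in\bZ[\uz]$. Applying it to the partial degrees, and using Jensen's formula for the Mahler measure, we get
\[
 s(G)\le Q\Big(Cg_2+\sum_{i=1}^2\frac{Nr_i\,s(\Phi_i)}{M_i}\Big)\le3C^5Qg_2
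\]
by \eqref{eq:Phi}, \eqref{eq:u} and \eqref{eq:HR}.

Fix $p\in\Omega_\uz$, and take the roots in an algebraic closure of the field of meromorphic germs at $p$. The germs $\varphi_\theta$ with $p_\theta=p$ are then distinct tuples $\zeta$. Gauss's lemma for an extension of $\ord_p$ gives
\[
 \ord_pG\ge\sum_{p_\theta=p}\ord_p(R_\theta\circ\varphi_\theta).
\]
Since $\uz$ is $C^{20N}$-generic, at most $(1+6C^5)C^{-20N}Q|\Omega_\uz|$ pairs are not good. There are at least $C^{-10N}Q|\Omega_\uz|$ pairs in all.
\end{proof}

We call a frame of type $i$ \emph{close} if some $b_l$ equals $\beta_i$ and if its germ $\varphi$ extends holomorphically to a polydisc centered at $p$, which contains a point $p'$ with
\begin{equation}\label{eq:close}
 \varphi_l(p')=\alpha \et \norm{\varphi(p')-\varphi(p)}_\infty\le e^{-cng_i/2}.
\end{equation}

\begin{lemma}\label{lem:close}
A proportion $(1-o(1))N/d_i$ of the frames of type $i$ are close.
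\end{lemma}

\begin{proof}
By Galois invariance, each $b_l$ is uniformly distributed in $\Omega_i$. As the $b_l$ are distinct, the frames that contain $\beta_i$ have proportion exactly $N/d_i$.

Put $K=\exp(n^{2/3}g_i)$. The numbers $(\partial f_l/\partial z)(p,b_l)$, where $z$ is any variable occurring in $f_l$, are non-zero. By \eqref{eq:value} and \eqref{eq:Phi}, they have height at most $4C^3g_i$. Averaging over Galois orbits, we see that they all have modulus at least $1/K$, except for a proportion at most $4N(N+1)C^3n^{-2/3}=o(1/d_i)$ of the frames. It remains to show that a frame with this property and with $b_l=\beta_i$ is close.

Each $f_m$ has total degree at most $C^3d_i=n^{1/2+o(1)}$, and the conjugates of $\beta_i$ have modulus at most $e^{g_i}$. So the moduli of the Taylor coefficients of $f_m$ at $(p,b_m)$ have sum at most $K$. Put $\rho=1/(4K^2)$. For $|T-b_m|=\rho$ and $\norm{\uz_i-p}_\infty\le\rho^2$, the term $(\partial f_m/\partial T)(p,b_m)(T-b_m)$ has modulus at least $\rho/K$, while the other terms total at most $K\rho^2$. By Rouch\'e's theorem, $\varphi$ is therefore holomorphic on the polydisc of radius $K^{-5}$, and $\norm{\varphi-\varphi(p)}_\infty\le1$ there.

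Let $z\ne T$ occur in $f_l$. Then $\sigma=(\partial\varphi_l/\partial z)(p)$ has modulus at least $K^{-2}$. If we add $x$ to the coordinate $z$ of $p$, with $|x|\le K^{-5}/2$, Cauchy's inequalities give $|\varphi_l-\beta_i-\sigma x|\le2K^{10}|x|^2$. Put $\delta=e^{-cng_i}\ge|\alpha-\beta_i|$. On the circle $|x|=2K^2\delta$, we have $|\sigma x|\ge2\delta$ and $2K^{10}|x|^2<\delta$. So Rouch\'e's theorem gives a point $p'$ with $\varphi_l(p')=\alpha$ and $|x|<2K^2\delta$. By Schwarz's lemma, $\norm{\varphi(p')-\varphi(p)}_\infty\le2K^7\delta\le\delta^{1/2}$.
\end{proof}

The weight $\mu_\theta$ may be large. The next lemma shows that this costs nothing.

\begin{lemma}\label{lem:jump}
Let $\theta$ be a pair of close frames, with points $p'_1,p'_2$ as in \eqref{eq:close}, and let $b'=\varphi_\theta(p_1',p_2')$. Then $\ord_{b'}R\ge\mu_\theta+g_2$.
\end{lemma}

\begin{proof}
Choose $l,m$ such that $X_l=Y_m=\alpha$ at $b'$. Let $V$ be the space of complex polynomials in $X_1,\dots,X_N$ with partial degrees less than $r_1$. For non-zero $A\in V$, let $A^*(\uz_1,\ux)$ be the lowest non-zero homogeneous part in $\ux$ of $A(\varphi_{\theta_1}(\uz_1)+\ux)$, and let $\mu(A)$ be its weight. Then $A$ has order at least $\mu(A)$ at $\varphi_{\theta_1}(p_1')$. If $A=(X_l-\alpha)^kA'$, then $\mu(A')=\mu(A)$ because $\varphi_l$ is not constant, and so this order is at least $\mu(A)+kg_1\ge\mu(A)+g_2$.

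Any two filtrations of a finite-dimensional vector space have a common adapted basis. Choose a basis $(A_s)$ of $V$ adapted both to the filtration defined by $\mu$ and to the subspace of multiples of $(X_l-\alpha)^k$. Then the $A_s^*$ are linearly independent over $\bC$. Choose a basis $(B_t)$ in the same way for the variables $Y_1,\dots,Y_N$, the germ $\varphi_{\theta_2}$ and the multiples of $Y_m-\alpha$.

Write $R=\sum c_{st}A_sB_t$. The products $A_s^*B_t^*$ are linearly independent, since their factors involve disjoint sets of variables. So $\mu_\theta$ is the minimum of $\mu(A_s)+\mu(B_t)$ over the terms with $c_{st}\neq0$. As $R\in((X_l-\alpha)^k,Y_m-\alpha)$, each such term has $(X_l-\alpha)^k\mid A_s$ or $(Y_m-\alpha)\mid B_t$. Its order at $b'$ is therefore at least $\mu_\theta+g_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:TS}]
For a good pair $\theta$, let $R'$ be the first derivative of $R$ that is non-zero at $b_\theta=(x_1,\dots,x_N,y_1,\dots,y_N)$, and put
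\[
 \ell(\theta)=\log|R'(b_\theta)|-\sum_{l=1}^N\big(r_1\log^+|x_l|+r_2\log^+|y_l|\big).
\]
The polynomial $R'$ has integer coefficients and depends only on the Galois orbit of $\theta$. So the product formula shows that the mean of $\ell$ over each orbit, and hence over all good pairs, is at least
\begin{equation}\label{eq:lower}
 -N(r_1a_1+r_2a_2)\ge-8Nug_2 .
\end{equation}

By \eqref{eq:HR}, we always have $\ell(\theta)\le g_2$. Suppose that both frames of $\theta$ are close. By \eqref{eq:good} and Lemma \ref{lem:jump}, $R'$ then has order at least $g_2/2$ at $b'$. Expanding $R'$ at $b'$ and using \eqref{eq:HR} and \eqref{eq:close}, we obtain
\begin{equation}\label{eq:upper}
 \ell(\theta)\le g_2-cng_2/4 .
\end{equation}

By Lemma \ref{lem:close}, the pairs of close frames form a proportion $(1-o(1))N^2/(d_1d_2)$ of all pairs. For given $l$ and $m$, the equality $(x_l,y_m)=(\beta_1,\beta_2)$ holds for a proportion at most $1/\Delta$ of each Galois orbit. So, by Lemma \ref{lem:zero}, the pairs of close frames that are not good form a proportion at most $N^2/(C\Delta)$ of all pairs. This is $o(N^2/(d_1d_2))$, by Proposition \ref{prop:Delta} and \eqref{eq:N}.

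Thus \eqref{eq:upper} holds for a proportion at least $N^2/(2d_1d_2)$ of the good pairs. Comparing with \eqref{eq:lower}, we conclude that
\[
 8Nu+1\ge\frac{cnN^2}{8d_1d_2}=\frac{cNu^2}{64}.
\]
This is impossible for large $n$, since $u\to\infty$.
\end{proof}

\end{document}
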